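\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\SL}{{\rm SL}}
\let\phi=\varphi

\begin{document}
\title{A $\mathcal Z$-structure for $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a boundary in the sense of Bestvina for $\SL(n,\Z)$, and more generally for every arithmetic subgroup of $\SL(n,\Delta)$, where $\Delta$ is a finite dimensional division algebra over $\Q$. It compactifies the thick part of the symmetric space. For $\SL(n,\Z)$ it is the one point compactification of the product of a punctured Cantor set with $\R^{n(n-1)/2-1}$.
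\end{abstract}

\maketitle

\section{Introduction}

The group $\SL(n,\Z)$ acts properly on the symmetric space $D$ of all euclidean norms on $\R^n$ for which $\Z^n$ has covolume one. Discarding the norms for which some sublattice has very small covolume leaves the \emph{thick part} $X$ of $D$. This is a deformation retract of $D$ with compact quotient \cite{Gr84}. In particular, torsion free subgroups of finite index have finite classifying spaces.

Another cocompact model is the bordification of $D$ by Borel and Serre \cite{BS73}. Its boundary has the homotopy type of the rational Tits building, and it shows that the virtual cohomological dimension of $\SL(n,\Z)$ is $n(n-1)/2$. The bordification is not compact, however.

For a hyperbolic group, a cocompact model can be compactified by the Gromov boundary, and the cohomology of the group at infinity can be read off from this boundary \cite{BM91}. Bestvina isolated the properties which make this work. We use the formulation of Lemma 1.3 of \cite{Be96} and allow torsion as in \cite{Dr06}.

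\begin{defi}[$\mathcal Z$-structure]\label{zstructure}
Let $\overline X$ be a compact metrizable space of finite dimension, let $Z\subset \overline X$ be closed and nowhere dense, and put $X=\overline X\setminus Z$. The pair $(\overline X,Z)$ is a \emph{$\mathcal Z$-structure} for a group $\Gamma$, and $Z$ is a \emph{boundary} of $\Gamma$, if the following holds.
\begin{enumerate}
\item $X$ is contractible and locally contractible.
\item Each neighborhood $U$ of a point of $Z$ contains a neighborhood $U'$ of this point such that $U'\cap X$ can be contracted to a point inside $U\cap X$.
\item $\Gamma$ acts properly and cocompactly on $X$.
\item If $K\subset X$ is compact and $\mathcal U$ is an open cover of $\overline X$, then for all but finitely many $g\in\Gamma$ the set $gK$ lies in a member of $\mathcal U$.
\end{enumerate}
\end{defi}

The first two conditions say that $\overline X$ is a euclidean retract and that $Z$ is a $\mathcal Z$-set in $\overline X$. If the action extends to $\overline X$, one speaks of an \emph{$\mathcal{EZ}$-structure} \cite{FL05}.

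Bestvina \cite{Be96} asked which groups with a finite classifying space have a boundary. Examples are hyperbolic and ${\rm CAT}(0)$ groups, systolic groups \cite{OP09} and Baumslag--Solitar groups \cite{GMT19}. The class is closed under free and direct products \cite{Ti11}, and it contains the torsion free relatively hyperbolic groups whose peripheral subgroups have a boundary \cite{Da03}. Mapping class groups were added recently by Hamenst\"adt \cite{H25} and by Durham, Minsky and Sisto \cite{DMS25}.

The construction in \cite{H25} is guided by the analogy between mapping class groups and lattices of higher rank. For these lattices themselves, none of the above methods applies. If $n\geq 3$, then $\SL(n,\Z)$ contains distorted cyclic subgroups, does not split, and is neither relatively nor hierarchically hyperbolic. The closure of $X$ in the visual compactification of $D$ satisfies (4) but not (2). As far as we know, no boundary has been constructed for any irreducible lattice of $\Q$-rank at least two. Our main result provides boundaries in every $\Q$-rank.

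\begin{theorem}\label{main}
Let $\Delta$ be a finite dimensional division algebra over $\Q$, let $n\geq 2$ and let $\Gamma$ be an arithmetic subgroup of $\SL(n,\Delta)$. Then the thick part $X$ of the symmetric space has a compactification $\overline X=X\cup Z$ such that $(\overline X,Z)$ is a $\mathcal Z$-structure for $\Gamma$.
\end{theorem}

The theorem covers $\SL(n,\Z)$, the special linear groups over rings of integers of number fields and over quaternion orders, and their subgroups of finite index. Up to commensurability, the groups in the theorem are precisely the non-uniform irreducible arithmetic lattices of inner type $A$.

The boundary is explicit, and in the most familiar cases it is very simple.

\begin{theorem}\label{explicit}
Suppose that $\Delta$ is a number field with a real place, and put $\ell=\dim D-n$, where $D$ is the symmetric space. Then $Z$ can be chosen to be the one point compactification of $\mathcal C\times\R^\ell$, where $\mathcal C$ is a Cantor set with one point removed. For $\SL(n,\Z)$ we have $\ell=n(n-1)/2-1$.
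\end{theorem}

The following consequence recovers the duality theorem of \cite{BS73} for these groups, without reference to the Tits building.

\begin{coro}\label{duality}
For $\Gamma$ as in Theorem \ref{explicit}, the group $H^k(\Gamma,\Z\Gamma)$ vanishes for $k\neq \ell+1$. For $k=\ell+1$ it is isomorphic to the group of compactly supported continuous functions $\mathcal C\to\Z$.
\end{coro}

Our result has two limitations. The compactification depends on the choice of an irrational hyperplane, and we do not obtain an $\mathcal{EZ}$-structure. In this respect the theorem is weaker than the one for mapping class groups. Furthermore, the proof uses that the group acts transitively on a projective space in which all obstacles are linear subspaces. It does not apply to symplectic or orthogonal groups.

\subsection*{Description of the boundary of $\SL(n,\Z)$}
Choose a linear functional $\eta$ on $\R^n$ which is injective on $\Q^n$, and let $\A=\{\eta=1\}$. A norm $x\in D$ is determined by three pieces of data: the point $p\in \A$ which is orthogonal to $\ker\eta$, a scale $t\in\R$, and the shape $y\in\R^\ell$ of the restriction of $x$ to $\ker\eta$. One may picture $x$ as an ellipsoid in $\A$ with center $p$, size $e^{-t}$ and shape $y$.

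Suppose that $x$ is thick, that $t$ is large and that $|y|/t$ is small. Then the ellipsoid misses all rational hyperplanes of small height by a wide margin. The side of such a hyperplane on which $p$ lies therefore does not change when $x$ is moved by a bounded amount. This leads us to cut $\A$ open along all rational hyperplanes, which produces a punctured Cantor set $\widehat\A$. A point of $\widehat\A$ together with a limit of $y/t$ in a small ball is a boundary point.

This accounts only for a narrow cone of directions in $D$. In the other directions, the thin part is modeled on arrangements of Schubert varieties, and we make no attempt to resolve them. Instead, \emph{all} remaining ways of going to infinity are collapsed to a single point. This is possible because the complement of the cone in $X$ can be pushed towards the irrational hyperplane $\ker\eta$, where it can be contracted.

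Several ingredients are classical. The thick part is defined with the canonical filtration of Stuhler and Grayson \cite{St76,Gr84}, and our flows are relatives of the geodesic action of \cite{BS73}. The translation between covolumes and distances to rational subspaces is the one of Dani \cite{Da85} and of Kleinbock and Margulis \cite{KM98}. For $n=2$, cutting at rational points is the blow-up of parabolic points used in \cite{Da03} and \cite{H25}. Corollary \ref{duality} matches the description of Steinberg modules by polytopes, see \cite{Du01}.

\subsection*{Overview of the article}
Section \ref{thick} introduces the thick part and the coordinates $(p,t,y)$. Section \ref{diophantine} contains the Diophantine estimate on which everything else depends. In Section \ref{flows} we use it to control two flows which preserve the thick part. The compactification is defined in Section \ref{topology}, and its local topology is studied in Section \ref{neighborhoods}. The proofs are completed in Section \ref{proofs}.

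\section{The thick part of the symmetric space}\label{thick}

Put $q=\dim_\Q\Delta$ and $V=\Delta^n$. A \emph{subspace} of $V$ always means a right $\Delta$-subspace. The group $\Gamma$ preserves a $\Z$-lattice $\Lambda\subset V$, and we fix an order $\mathcal O\subset\Delta$ with $\Lambda\mathcal O=\Lambda$. The letter $C$ denotes a positive constant whose value may change from line to line.

\subsection{Covolumes}
Write $\Delta\otimes\R=\prod_{i\geq 0} M_{r_i}(\F_i)$ with $\F_i\in\{\R,\mathbb C,\mathbb H\}$. Splitting matrices into their columns gives
\[V\otimes\R=\bigoplus_i V_i^{\,r_i},\qquad V_i=\F_i^{\,nr_i}.\]
In the same way, a subspace $W$ determines $\F_i$-subspaces $W_i\subset V_i$ with $W\otimes\R=\bigoplus W_i^{\,r_i}$. A $\Delta$-linear map $\phi:V\to\Delta$ determines $\F_i$-linear maps $\phi_i:V_i\to\F_i^{\,r_i}$.

A tuple of hermitian norms on the spaces $V_i$ defines a euclidean norm on $V\otimes\R$. Fix a tuple $x_0$ for which $\Lambda$ has covolume one. The symmetric space $D$ is the set of all tuples which induce the same volume as $x_0$ on each $V_i$.

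The factor $i=0$ will play a special role. We abbreviate
\[\F=\F_0,\qquad r=r_0,\qquad N=nr,\qquad f=\dim_\R\F.\]
For $\SL(n,\Z)$ there is only one factor, and $\F=\R$, $q=r=f=1$, $N=n$.

For a subspace $W$, let $c_W$ be the codimension of $W_0$ in $V_0$ over $\F$, and define
\[b_W(x)=\frac1{fr}\log{\rm covol}_x(\Lambda\cap W),\qquad h_W=b_W(x_0).\]
Thus $b_0=b_V=0$. We use two standard facts about lattices \cite{St76,Gr84}. First,
\begin{equation}\label{submodular}
b_{W\cap W'}+b_{W+W'}\leq b_W+b_{W'}.
\end{equation}
Second, on a compact subset of $D$, only finitely many of the functions $b_W$ take a value below a given constant. In particular, the numbers $h_W$ are bounded from below.

For $W\neq V$ put
\[u_W=-\frac{b_W}{c_W}-N(N-c_W),\qquad m=\max_{W\neq V}u_W.\]
As $u_0=0$, we have $m\geq 0$. Locally, $m$ is the maximum of finitely many smooth functions. Define the \emph{thick part} by
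\[X=\{x\in D\mid m(x)=0\}.\]
A subspace $W\neq 0,V$ is called \emph{active} at $x$ if $u_W(x)>m(x)-1$.

\begin{lemma}\label{active}
\begin{enumerate}
\item The subspaces which are active at $x$ form a chain, and they satisfy $b_W(x)\leq 0$.
\item If $W$ is active or $W=V$, and if $U\subset W$ has codimension one over $\Delta$, then $b_W-b_U\leq rm+C$.
\item $\Gamma$ acts properly and cocompactly on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $W,W'$ are active and that neither contains the other. Write $c,c',c_\cap,c_+$ for the codimensions of $W,W',W\cap W',W+W'$, so that $c_\cap+c_+=c+c'$. The function $g(c)=c(N-c)$ satisfies
\[g(c)+g(c')-g(c_\cap)-g(c_+)=2(c_\cap-c)(c_\cap-c')\geq 2.\]
We have $c_Wu_W=-b_W-Ng(c_W)$, and we read this as $0$ for $W=V$. Then (\ref{submodular}) gives
\[(c+c')m\geq c_\cap u_{W\cap W'}+c_+u_{W+W'}\geq cu_W+c'u_{W'}+2N>(c+c')(m-1)+2N.\]
This is impossible since $c+c'<2N$. The bound $b_W\leq 0$ follows from $u_W>-1$.

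For (2), the definitions give $b_W\leq -c_Wm+N$ and $b_U\geq -(c_W+r)m-N^3$.

The set $X$ is closed and $\Gamma$-invariant. Let $x\in X$ and $0\neq w\in\Lambda$. Right multiplication by a fixed element of $\Delta$ has operator norm bounded independently of $x$. Hence the lattice $w\mathcal O\subset\Lambda\cap w\Delta$ has covolume at most $C|w|_x^q$. Since $b_{w\Delta}(x)\geq -N^3$, the norm $|w|_x$ is bounded from below. Now (3) follows from Mahler's compactness criterion, see Section 8 of \cite{Bo69}.
\end{proof}

\subsection{Coordinates}
There are only countably many subspaces. We can therefore choose an $\F$-linear functional $\eta:V_0\to\F$ which does not vanish identically on $W_0$ for any $W\neq 0$. Put $H=\ker\eta$ and $\A=\{\eta=1\}$. After rescaling $\eta$, the point $o\in\A$ which is $x_0$-orthogonal to $H$ has $x_0$-norm one.

Let $Y$ be the product of the factors of $D$ with index $i\neq0$ and the space of hermitian norms on $H$ which have the same volume as $x_0$. This is a symmetric space of nonpositive curvature with a basepoint given by $x_0$. We identify $Y$ with $\R^\ell$ by the exponential map at the basepoint. Then $|y|$ is the distance of $y$ from the basepoint, and $|y-y'|$ is at most the distance between $y$ and $y'$ in $Y$. The norm on $H$ defined by $y$ is denoted by $|\cdot|_y$. For $z\in H$ we put $|z|=|z|_0$, and for $p\in\A$ we put $|p|=|p-o|$.

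Every $x\in D$ is described by a unique triple $(p,t,y)\in\A\times\R\times Y$, in such a way that the norm on $V_0$ is
\begin{equation}\label{norm}
|pa+z|_x^2=e^{2t/N}\bigl(e^{-2t}|a|^2+|z|_y^2\bigr)\qquad(a\in\F,\ z\in H).
\end{equation}
Here $p$ is the point of $\A$ which is $x$-orthogonal to $H$.

For $W\neq 0$, the set $W_0\cap\A$ is a non-empty affine subspace of $\A$. Let $p_W$ be its point closest to $p$ for the norm $|\cdot|_y$, and put $d_W=|p-p_W|_y$. The $x$-distance from $p_W$ to $W_0\cap H$ equals $e^{t/N}(e^{-2t}+d_W^2)^{1/2}$. Computing volumes in $W_0$ with $p_W$ and a basis of $W_0\cap H$, we find
\begin{equation}\label{formula}
b_W(x)=\Bigl(1-\frac{c_W}N\Bigr)t+\frac12\log\bigl(e^{-2t}+d_W^2\bigr)+\beta_W(y),
\end{equation}
where $\beta_W$ depends only on $y$.

Fix $L\geq 1$ such that the following functions on $Y$ are $L$-Lipschitz: the logarithms of the norms of nonzero vectors in $H$ or in $V_i$ $(i\neq 0)$, and all the functions $\beta_W$. For fixed $p\notin W_0$, the function $\log d_W$ is then $L$-Lipschitz as well. Evaluating (\ref{formula}) at $x_0=(o,0,0)$ and using $p_W\in W_0\cap\A$ gives
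\begin{equation}\label{height}
h_W\leq\beta_W(y)+L|y|+\log\bigl(1+|p|+|p-p_W|\bigr).
\end{equation}

\section{A Diophantine estimate}\label{diophantine}

Let $\Phi$ be the countable set of nonzero $\Delta$-linear maps $\phi:V\to\Delta$ with $\phi(\Lambda)\subset\mathcal O$. For $\SL(n,\Z)$ these are the nonzero integral linear forms. We write $\phi(w)$ for $\phi_0(w)\in\F^r$ if $w\in V_0$, and we put
\[|\phi|=1+\max_i\|\phi_i\|_{x_0}.\]
If $\phi(p)\neq 0$, we call the unit vector $\sigma_\phi(p)=\phi(p)/|\phi(p)|$ the \emph{phase} of $\phi$ at $p$. For $\SL(n,\Z)$ it is a sign.

The next lemma says that an active subspace either lies in $\ker\phi$ or is much closer to $p$ than $\ker\phi$ is.

\begin{lemma}\label{key}
There is a constant $B\geq\max\{L,(n+1)q\}$ with the following property. Let $x=(p,t,y)\in D$ and $\phi\in\Phi$, and assume that
\[E(x,\phi)=B\,|\phi|^B\exp\bigl(B|y|+m(x)-t/N\bigr)\]
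is at most one. Let $W$ be equal to $V$ or active at $x$, and assume that $\phi$ does not vanish on $W$. Then
\[|\phi|\,e^{L|y|}\max\{d_W,e^{-t}\}\leq E(x,\phi)\,|\phi(p)|.\]
\end{lemma}
\begin{proof}
Put $M=|\phi|e^{L|y|}\geq 1$. This number bounds the operator norm of $\phi$ on $(H,|\cdot|_y)$, and it bounds the $x$-operator norms of the maps $\phi_i$ for $i\neq 0$.

Let $U=W\cap\ker\phi$. The group $\phi(\Lambda\cap W)$ is a sublattice of finite index in $\mathcal O$, so its covolume is bounded from below. This covolume equals $Je^{fr(b_W-b_U)}$, where $J$ is the Jacobian of $\phi$ on the orthogonal complement of $U\otimes\R$ in $W\otimes\R$. We have $J\leq \|\phi|_{W_0}\|_x^{fr^2}M^q$. By part (2) of Lemma \ref{active}, it follows that
\begin{equation}\label{lower}
\|\phi|_{W_0}\|_x\geq G:=C_0^{-1}M^{-q}e^{-m}
\end{equation}
for a constant $C_0$. Up to this point we have not used the bound on $E=E(x,\phi)$. Choose $B$ so large that $2Me^{-t/N}\leq EG$ always holds.

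By (\ref{lower}) there is a vector $w=pa+z\in W_0$ with $|w|_x=1$ and $|\phi(w)|\geq G$. From (\ref{norm}) we get
\[|z|_y\leq e^{-t/N},\qquad |a|\leq e^{t-t/N}.\]
Hence $|\phi(z)|\leq Me^{-t/N}\leq G/2$, and therefore
\[|\phi(p)|\,|a|\geq G/2\geq Me^{-t/N}/E.\]
The upper bound for $|a|$ now yields $Me^{-t}\leq E|\phi(p)|$. Moreover $a\neq 0$, and $wa^{-1}=p+za^{-1}$ is a point of $W_0\cap\A$. Thus $Md_W\leq Me^{-t/N}/|a|\leq E|\phi(p)|$.
\end{proof}

For the rest of the article we fix
\[\gamma=\frac1{8BN},\qquad\delta=\frac{\gamma}{10N^2},\qquad\alpha=\frac\delta{4B},\]
and we put $\Phi_T=\{\phi\in\Phi\mid|\phi|\leq e^{\gamma T}\}$. These choices ensure that
\begin{equation}\label{onX}
E(x,\phi)\leq Be^{-3t/4N}\qquad\text{if }x\in X,\ t>0,\ |y|\leq\alpha t,\ \phi\in\Phi_t,
\end{equation}
\begin{equation}\label{offX}
E(x,\phi)\leq B|\phi|^Be^{-\delta t/2}\qquad\text{if }m(x)\leq(1/N-\delta)t,\ |y|\leq\alpha t.
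\end{equation}

We also need to know that active subspaces pass close to $p$ in absolute terms.

\begin{lemma}\label{close}
For every $R\geq 0$ there is a constant $C_R$ such that
\[|p-p_W|\leq C_R\,e^{-t/2N}(1+|p|)\]
whenever $|y|\leq\alpha t+R$ and $W$ is active at $(p,t,y)$.
\end{lemma}
\begin{proof}
Put $s=|p-p_W|\leq e^{L|y|}d_W$. Since $b_W\leq 0$, formulas (\ref{formula}) and (\ref{height}) give
\[\frac s{1+|p|+s}\leq\exp\Bigl(-h_W+2L|y|-\bigl(1-\tfrac{c_W}N\bigr)t\Bigr)\leq Ce^{-h_W-t/2N}.\]
For the second inequality we used that $t\geq -R/\alpha$, that $c_W\leq N-1$ and that $2L\alpha\leq 1/2N$. If the right hand side is at most $1/2$, the claim follows since $h_W$ is bounded from below. Otherwise $h_W$ and $t$ are bounded from above. Then $W$ belongs to a finite set and $(t,y)$ to a compact set, both depending only on $R$, and $s\leq C(1+|p|)$ is clear.
\end{proof}

Call a point $(p,T,y)\in D$ with $T>0$ \emph{regular} if $|y|\leq\alpha T$ and
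\[|\phi(p)|\geq e^{-T+T/2N}\qquad\text{for all }\phi\in\Phi_T.\]
Regular points need not be thick. The next lemma bounds how thin they can be.

\begin{lemma}\label{regular}
Let $R>0$.
\begin{enumerate}
\item If $T$ is large, then every regular point $x=(p,T,y)$ with $|p|\leq R$ satisfies $m(x)\leq(1/N-\delta)T$.
\item The Lebesgue measure of the set of all $p$ with $|p|\leq R$ for which $(p,T,0)$ is not regular tends to zero as $T\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $u_W(x)>(1/N-\delta)T$. Then $W\neq 0$ and $b_W(x)<-c_W(1/N-\delta)T$. By (\ref{formula}), writing $d=d_W$, we obtain
\[\tfrac12\log(1+e^{2T}d^2)+\beta_W(y)<N\delta T.\]
By (\ref{height}) we have $h_W\leq\beta_W(y)+2L\alpha T+\frac12\log(1+d^2)+C$, with $C$ depending on $R$. For large $T$ this gives
\[h_W+\frac12\log\frac{1+e^{2T}d^2}{1+d^2}\leq(N+1)\delta T.\]
The logarithm is nonnegative and $h_W$ is bounded from below. For large $T$ we conclude that
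\[h_W\leq(N+1)\delta T,\qquad d\leq 2e^{-T+(N+2)\delta T}.\]

The annihilator of $W$ in the dual lattice of $\Lambda$ has covolume $e^{frh_W}$. By Minkowski's theorem it contains a nonzero element of norm at most $C\max\{1,e^{frh_W}\}$. This element equals ${\rm Tr}_{\Delta/\Q}\circ\phi$ for a $\Delta$-linear map $\phi$, and $\phi$ vanishes on $W$ since $W$ is a $\Delta$-subspace. After multiplication with a fixed integer we have $\phi\in\Phi$. As $fr\leq 2N$,
\[|\phi|\leq Ce^{2N(N+1)\delta T},\qquad|\phi(p)|=|\phi(p-p_W)|\leq|\phi|e^{L|y|}d\leq Ce^{-T+5N^2\delta T}.\]
Now $2N(N+1)\delta\leq 5N^2\delta=\gamma/2<1/2N$. For large $T$, the map $\phi$ therefore belongs to $\Phi_T$ and violates regularity. This proves (1).

For (2), apply (\ref{lower}) with $x=x_0$ and $W=V$. It shows that $\phi_0$ has norm at least $C^{-1}|\phi|^{-q}$. Hence the set of $p$ with $|p|\leq R$ and $|\phi(p)|\leq s$ has measure at most $Cs|\phi|^q$. The set $\Phi_T$ has at most $Ce^{nq\gamma T}$ elements. As $(n+1)q\leq B$, the measure in question is at most $C\exp(B\gamma T-T+T/2N)$, which tends to zero.
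\end{proof}

\section{Two flows}\label{flows}

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. Define a locally Lipschitz map $P:D\to H$ by
\[P(x)=\sum_{W\neq 0,V}\chi(m-u_W)\,(p-p_W).\]
Only active subspaces contribute to this sum, so it has fewer than $n$ nonzero terms. Moving $p$ in the direction $P(x)$ pushes it away from all active subspaces at once. We consider
\begin{align*}
&\text{the \emph{vertical flow}}&&\dot p=P,\quad\dot t=-1,\quad\dot y=0&&\text{on }D,\\
&\text{the \emph{radial flow}}&&\dot p=P,\quad\dot t=-1,\quad\dot y=-y/t&&\text{on }\{t>0,\ |y|\leq\alpha t\}.
\end{align*}
The radial flow preserves $y/t$, and it moves $y$ along a geodesic of $Y$ with speed at most $\alpha$.

By Lemma \ref{close}, as long as $|y|\leq\alpha t+R$ we have
\begin{equation}\label{drift}
|\dot p|\leq nC_R\,e^{-t/2N}(1+|p|).
\end{equation}
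Hence vertical flow lines exist for all positive times, and radial flow lines exist as long as $t>0$.

\begin{lemma}\label{rate}
Along both flows, $m$ decreases at a rate of at least $1/N-\delta/2$ wherever it is positive. In particular, both flows preserve $X$.
\end{lemma}
\begin{proof}
Assume that $m(x)>0$, and let $W$ be any subspace with $u_W(x)=m(x)$. Then $W$ is active and $\chi(m-u_W)=1$. Every active subspace $W'$ either contains $W$ or is contained in $W$. For the real scalar product defined by $y$ we therefore have
\[\langle p-p_W,p-p_{W'}\rangle_y=\min\{d_W,d_{W'}\}^2\geq 0.\]
Thus the motion of $p$ increases $\frac12d_W^2$ at a rate of at least $d_W^2$. The motion of $y$ changes $\frac12d_W^2$ at a rate of at most $L\alpha d_W^2$, and it changes $\beta_W$ at a rate of at most $L\alpha$. Differentiating (\ref{formula}) gives
\[\dot b_W\geq-\Bigl(1-\frac{c_W}N\Bigr)+\frac{e^{-2t}+d_W^2}{e^{-2t}+d_W^2}-2L\alpha\geq\frac{c_W}N-\frac\delta2.\]
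Hence $\dot u_W\leq-1/N+\delta/2$. As $m$ is locally a maximum of finitely many of the functions $u_W$, the lemma follows.
\end{proof}

The first time $\tau(x)$ at which the flow line of $x$ meets $X$ is a continuous function of $x$ where it is defined. Namely, if $s<\tau(x)$, then $m$ is positive up to time $s$ on the flow lines of points near $x$. On the other hand, on these flow lines $m$ is small at time $\tau(x)$, and by Lemma \ref{rate} they reach $X$ shortly afterwards. For the vertical flow, $\tau$ is defined on all of $D$. We obtain

\begin{corollary}\label{contractible}
$X$ is a deformation retract of $D$. In particular, $X$ is contractible and locally contractible. For every $T\in\R$, the set $X\cap\{t\leq T\}$ is contractible.
\end{corollary}
\begin{proof}
Only the last claim needs a comment. Applying the vertical flow for the time $\max\{0,t-T\}$ retracts $X$ onto $X\cap\{t\leq T\}$.
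\end{proof}

The flows can change $|\phi(p)|$ by a large factor. The point of Lemma \ref{key} is that they hardly change the phase.

\begin{lemma}\label{phase}
Let $\phi\in\Phi$. At each point $x$ with $E(x,\phi)\leq 1$ we have $\phi(p)\neq 0$, and along the flow line through $x$ the phase $\sigma_\phi(p)$ moves with speed at most $nE(x,\phi)$.
\end{lemma}
\begin{proof}
The first claim is Lemma \ref{key} for $W=V$. Let $W$ be active. If $\phi$ vanishes on $W$, then $\phi(p-p_W)=\phi(p)$. Otherwise Lemma \ref{key} gives
\[|\phi(p-p_W)|\leq|\phi|e^{L|y|}d_W\leq E(x,\phi)|\phi(p)|.\]
Thus $\phi(\dot p)$ is the sum of a real multiple of $\phi(p)$ and a vector of norm at most $nE(x,\phi)|\phi(p)|$.
\end{proof}

We measure distances between phases by the angle $\angle$. The following proposition moves regular points into the thick part with almost no change in the data which will define the boundary.

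\begin{proposition}\label{thicken}
Let $R,\epsilon>0$ and let $F\subset\Phi$ be finite. For all sufficiently large $T$ there is a continuous map $\rho$ from the set of regular points $x=(p,T,y)$ with $|p|\leq R$ into $X$ with the following properties.
\begin{enumerate}
\item $\rho(x)=x$ if $x\in X$.
\item If $\rho(x)=(p',t',y')$, then $t'\geq\delta T$, $y'/t'=y/T$ and $|p'-p|<\epsilon$. Moreover $\angle(\sigma_\phi(p'),\sigma_\phi(p))<\epsilon$ for all $\phi\in F$.
\end{enumerate}
\end{proposition}
\begin{proof}
Follow the radial flow line of $x$. By Lemma \ref{regular} and Lemma \ref{rate}, until it meets $X$ we have
\[0<m\leq\Bigl(\frac1N-\delta\Bigr)T-\Bigl(\frac1N-\frac\delta2\Bigr)(T-t)=\Bigl(\frac1N-\delta\Bigr)t-\frac\delta2(T-t).\]
This forces $t>N\delta T/2\geq\delta T$. So the flow line meets $X$ at a level $t'\geq\delta T$. Let $\rho(x)$ be the first such point. The map $\rho$ is continuous since $\tau$ is.

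The same inequality shows that (\ref{offX}) applies along this part of the flow line. By Lemma \ref{phase}, for large $T$ the phase of $\phi\in F$ changes by at most
\[nB|\phi|^B\int_{\delta T}^\infty e^{-\delta t/2}\,dt.\]
By (\ref{drift}), the point $p$ moves by at most $Ce^{-\delta T/2N}$, where $C$ depends on $R$. Both bounds tend to zero as $T\to\infty$.
\end{proof}

\section{A compactification of the thick part}\label{topology}

Let $\A^\circ$ be the set of all $p\in\A$ with $\phi(p)\neq 0$ for every $\phi\in\Phi$. Its complement is a countable union of proper affine subspaces. Let $\mathbb B$ be the closed unit ball of $\F^r$, and define $\widehat\A$ to be the closure of
\[\bigl\{\bigl(p,(\sigma_\phi(p))_{\phi\in\Phi}\bigr)\mid p\in\A^\circ\bigr\}\quad\text{in}\quad\A\times\mathbb B^\Phi.\]
The space $\widehat\A$ is locally compact and metrizable, and it projects properly onto $\A$.

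Let $\Omega=\{\lambda\in\R^\ell\mid|\lambda|<\alpha\}$. We identify $\lambda\in\Omega$ with the endpoint of the ray through $(1,\lambda)$ in the radial compactification of $\R\times\R^\ell$. Then $(\R\times\R^\ell)\cup\Omega$ is an open subset of this compactification. The map
\[x=(p,t,y)\mapsto\Bigl(p,\ \Bigl(\frac{\phi(p)}{|\phi(p)|+e^{-t}}\Bigr)_{\phi\in\Phi},\ (t,y)\Bigr)\]
embeds $X$ into the locally compact metrizable space
\[\A\times\mathbb B^\Phi\times\bigl((\R\times\R^\ell)\cup\Omega\bigr).\]
Let $X^+$ be the closure of the image. Since $X$ is closed in $D$, the part of $X^+$ over $\R\times\R^\ell$ is just $X$. Thus $X$ is open and dense in $X^+$. The space $X^+$ is not compact, as $t$ is not bounded from below on $X$. Define
\[\overline X=X^+\cup\{\infty\},\qquad Z=\overline X\setminus X,\]
where $\overline X$ is the one point compactification. It is compact and metrizable, and $Z$ is closed and nowhere dense in $\overline X$.

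Consider a sequence $x_j=(p_j,t_j,y_j)\in X$ with $t_j\to\infty$ and $y_j/t_j\to\lambda\in\Omega$. For each $\phi\in\Phi$, the estimate (\ref{onX}) and Lemma \ref{key} with $W=V$ show that $e^{t_j}|\phi(p_j)|\to\infty$. The term $e^{-t}$ in the embedding is therefore irrelevant in the limit. So a sequence in $X$ converges to $z=(p_*,(\sigma_\phi^*),\lambda)$ if and only if
\begin{equation}\label{convergence}
t_j\to\infty,\quad p_j\to p_*,\quad y_j/t_j\to\lambda,\quad\sigma_\phi(p_j)\to\sigma_\phi^*\ \text{ for all }\phi\in\Phi.
\end{equation}
For $z\in\widehat\A\times\Omega$, for $T,\epsilon>0$ and for a finite set $F\subset\Phi$, let $U_z(T,\epsilon,F)$ be the set of all $(p,t,y)\in X$ with
\[t>T,\quad|p-p_*|<\epsilon,\quad|y/t-\lambda|<\epsilon,\quad\phi(p)\neq 0\text{ and }\angle(\sigma_\phi(p),\sigma_\phi^*)<\epsilon\ \text{ for }\phi\in F.\]
By (\ref{convergence}), each of these sets contains the intersection of $X$ with a neighborhood of $z$. Conversely, each neighborhood of $z$ contains one of these sets.

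\begin{proposition}\label{boundary}
$Z$ is the one point compactification of $\widehat\A\times\Omega$. The space $\overline X$ has finite dimension.
\end{proposition}
\begin{proof}
In (\ref{convergence}) we can move $p_j$ slightly into $\A^\circ$ without changing the limits. Thus $X^+\setminus X\subset\widehat\A\times\Omega$.

Conversely, let $z\in\widehat\A\times\Omega$. We show that each set $U_z(T_0,\epsilon,F)$ is non-empty. The set of all $p\in\A$ with $|p-p_*|<\epsilon/2$ and $\angle(\sigma_\phi(p),\sigma_\phi^*)<\epsilon/2$ for $\phi\in F$ is open. It is non-empty by the definition of $\widehat\A$. By part (2) of Lemma \ref{regular}, for large $T$ it contains a point $p$ such that $(p,T,T\lambda)$ is regular. Proposition \ref{thicken} then provides a point $\rho(p,T,T\lambda)\in U_z(T_0,\epsilon,F)$.

For a finite set $F\subset\Phi$ and a ball in $\A$, the closure of the graph of $(\sigma_\phi)_{\phi\in F}$ over the ball is a compact semialgebraic set of dimension $\dim\A$. Every compact subset of $\widehat\A$ lies in an inverse limit of such sets, so it has dimension at most $\dim\A$. Hence $\overline X$ is a countable union of compact sets of dimension at most $\dim D$. The countable sum theorem completes the proof.
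\end{proof}

\begin{example}
For $\SL(2,\Z)$ we have $\ell=0$, and $\A$ is the boundary of the hyperbolic plane with one irrational point removed. The space $\widehat\A$ is obtained by doubling every rational point, and $\infty$ restores the missing point. Thus $Z$ is the Gromov boundary of the group. For $\SL(3,\Z)$, the space $\A$ is a plane which is cut open along all rational lines. Over each point of $\widehat\A$ there is an open disk $\Omega$, and the point $\infty$ closes all of these disks up to spheres.\hfill$\blacksquare$
\end{example}

We next verify that translates of compact sets become small.

\begin{proposition}\label{small}
Let $x_j,x_j'\in X$ be sequences at bounded distance in $D$. If $x_j\to z\in Z$, then $x_j'\to z$.
\end{proposition}
\begin{proof}
Assume first that $z\neq\infty$. The norms $x_j$ and $x_j'$ are uniformly bilipschitz equivalent. Restricting them to $H$ and to $V_i$ $(i\neq 0)$ shows that $|t_j-t_j'|$ and $|y_j-y_j'|$ are bounded. Evaluating both norms on $p_j'$ and using (\ref{norm}) gives
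\[|p_j'-p_j|_{y_j}\leq Ce^{-t_j}.\]
For large $j$ we have $|y_j|\leq\alpha t_j$, and hence $|p_j'-p_j|\to 0$. Let $\phi\in\Phi$. By (\ref{onX}) we have $E(x_j,\phi)\to 0$, and Lemma \ref{key} with $W=V$ yields
\[|\phi(p_j')-\phi(p_j)|\leq C|\phi|e^{L|y_j|}e^{-t_j}\leq CE(x_j,\phi)|\phi(p_j)|.\]
So the phases of $\phi$ at $p_j$ and $p_j'$ have the same limit, and $x_j'\to z$ by (\ref{convergence}).

Now let $z=\infty$. The sequence $x_j'$ leaves every compact subset of $X$. If a subsequence converged to a point of $Z\setminus\{\infty\}$, then by the first part, so would the corresponding subsequence of $x_j$. Hence $x_j'\to\infty$.
\end{proof}

\section{Neighborhoods of boundary points}\label{neighborhoods}

In this section we establish property (2) of Definition \ref{zstructure}. The points of $\widehat\A\times\Omega$ and the point $\infty$ are treated separately.

\subsection{Points in the cone}
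Prescribing phases is a convex condition on $p$, but thickness is not. We first flow down to a fixed level, then contract inside a convex set of regular points, and finally push this contraction back into $X$.

\begin{proposition}\label{conepoints}
Let $z\in\widehat\A\times\Omega$, let $T_0,\epsilon>0$ and let $F\subset\Phi$ be finite. For sufficiently large $T$, the inclusion
\[U'=U_z(T,\epsilon/4,\Phi_T)\longrightarrow U=U_z(T_0,\epsilon,F)\]
is null-homotopic, provided that $\epsilon<1$ and $|\lambda|+\epsilon<\alpha$.
\end{proposition}
\begin{proof}
We may assume that $\delta T>T_0$ and $F\subset\Phi_T$. Let $Q\subset D$ be the set of all points $(p,T,y)$ such that
\[|p-p_*|\leq\epsilon/2,\qquad|y/T-\lambda|\leq\epsilon/2,\]
and such that for every $\phi\in\Phi_T$,
\[\angle(\phi(p),\sigma_\phi^*)\leq\epsilon/2\qquad\text{and}\qquad\langle\phi(p),\sigma_\phi^*\rangle\geq e^{-T+T/2N}.\]
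Here $\langle\, ,\rangle$ is the real scalar product on $\F^r$. The set $Q$ is convex in the coordinates $(p,y)$, and it consists of regular points.

\smallskip\noindent
{\bf Claim:} For large $T$, the radial flow deforms $U'$ inside $U$ into $Q\cap X$.

\smallskip\noindent
\emph{Proof of the claim:} Move each point of $U'$ along its radial flow line down to the level $t=T$. By Lemma \ref{rate} the flow line stays in $X$, and $y/t$ is constant along it. By (\ref{drift}), the point $p$ moves by at most $Ce^{-T/2N}$.

Let $\phi\in\Phi_T$. Then $\phi\in\Phi_t$ for all $t\geq T$, so (\ref{onX}) holds along the flow line. By Lemma \ref{phase}, the phase of $\phi$ changes by at most $Ce^{-3T/4N}$, where $C$ does not depend on $\phi$ or $T$. For large $T$ both changes are smaller than $\epsilon/4$. So the flow line stays in $U$, and its endpoint satisfies all conditions in the definition of $Q$ except perhaps the last one.

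At the endpoint, Lemma \ref{key} with $W=V$ and (\ref{onX}) give
\[|\phi(p)|\geq B^{-1}e^{-T+3T/4N}.\]
The angle between $\phi(p)$ and $\sigma_\phi^*$ is at most $1/2$. Hence the last condition holds as well if $T$ is large.\hfill$\blacksquare$
\smallskip

Apply Proposition \ref{thicken} with $R=|p_*|+1$, with the set $F$ and with $\epsilon/2$ in place of $\epsilon$. For large $T$ we obtain a continuous map $\rho:Q\to U$ which is the identity on $Q\cap X$. The inclusion $Q\cap X\to U$ thus factors through the contractible set $Q$. Together with the claim, this proves the proposition.
\end{proof}

\subsection{The collapsed point}
For $0<a<\alpha$ and $R,S>0$ define
\[K(a,R,S)=\{(p,t,y)\in X\mid|y|\leq at+R,\ |p|\leq S\}.\]
This set is closed in $X$, and its closure in $X^+$ is compact. Every compact subset of $X^+$ meets $X$ in a subset of some $K(a,R,S)$. So the sets $X\setminus K(a,R,S)$ are the intersections with $X$ of a neighborhood basis of $\infty$.

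\begin{proposition}\label{infinity}
For all $a,R,S$ there is some $S'>S$ such that the inclusion
\[X\setminus K(a,R,S')\longrightarrow X\setminus K(a,R,S)\]
is null-homotopic.
\end{proposition}
\begin{proof}
Put $\mathcal N=\{(t,y)\mid|y|\leq at+R\}$. On $\mathcal N$ we have $t\geq-R/a$, and $\mathcal N$ is contained in a set of the form $\{|y|\leq\alpha t+R'\}$. Consider a vertical flow line. As $t$ decreases and $y$ is constant, once $(t,y)$ is outside $\mathcal N$ it stays outside. While $(t,y)\in\mathcal N$, the estimate (\ref{drift}) shows that $\log(1+|p|)$ changes in total by at most
\[nC_{R'}\int_{-R/a}^\infty e^{-t/2N}\,dt<\infty.\]
Hence if $S'$ is large, no vertical flow line which starts in $X\setminus K(a,R,S')$ meets $K(a,R,S)$. By Lemma \ref{rate} these flow lines stay in $X$.

Choose $T<-R/a$. Flowing for the time $\max\{0,t-T\}$ deforms $X\setminus K(a,R,S')$ inside $X\setminus K(a,R,S)$ into $X\cap\{t\leq T\}$. This set is disjoint from $K(a,R,S)$, and it is contractible by Corollary \ref{contractible}.
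\end{proof}

\section{Proof of the main theorem}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{topology}, the space $\overline X$ is compact, metrizable and finite dimensional, and $Z$ is closed and nowhere dense. We go through the conditions in Definition \ref{zstructure}.

Condition (1) is Corollary \ref{contractible}. Condition (2) follows from Proposition \ref{conepoints} for the points of $\widehat\A\times\Omega$, and from Proposition \ref{infinity} for the point $\infty$. Condition (3) is part (3) of Lemma \ref{active}.

Suppose that (4) fails for a compact set $K\subset X$ and an open cover $\mathcal U$. Then there are distinct elements $g_j\in\Gamma$ such that no $g_jK$ lies in a member of $\mathcal U$. Choose $x\in K$. Since the action is proper, after passing to a subsequence $g_jx$ converges to a point $z\in Z$. Let $U\in\mathcal U$ contain $z$, and choose $x_j'\in g_jK\setminus U$. As $\Gamma$ acts by isometries on $D$, the sequences $g_jx$ and $x_j'$ are at bounded distance. Proposition \ref{small} gives $x_j'\to z$, a contradiction.
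\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Take the real place as the factor $i=0$. Then $\F=\R$, $r=1$ and $\dim\A=n-1$, so that $\ell=\dim D-n$. All phases are signs. The positive multiples of the forms $\phi_0$ $(\phi\in\Phi)$ are dense in the dual space of $V_0$. Hence for any two distinct points of $\A$, some $\phi\in\Phi$ is positive on one and negative on the other. So the projection $\widehat\A\to\{\pm1\}^\Phi$ is injective, and $\widehat\A$ is totally disconnected.

Every non-empty open subset of $\widehat\A$ contains the points coming from the intersection of $\A^\circ$ with a non-empty open subset of $\A$. Thus $\widehat\A$ has no isolated points. It is locally compact, metrizable and not compact, so it is homeomorphic to a Cantor set with one point removed. As $\Omega$ is homeomorphic to $\R^\ell$, the theorem follows from Proposition \ref{boundary}.
\end{proof}

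\begin{proof}[Proof of Corollary \ref{duality}]
The space $\overline X$ is contractible \cite{Be96}. The exact sequence of the pair $(\overline X,Z)$ in \v Cech cohomology and the K\"unneth formula give
\[H^k(\Gamma,\Z\Gamma)=H^k_c(X)=\widetilde H^{k-1}(Z)=H_c^{k-1}(\widehat\A\times\R^\ell)=H_c^{k-1-\ell}(\widehat\A).\]
Since $\widehat\A$ is totally disconnected, only the degree $k=\ell+1$ contributes.
\end{proof}

\begin{remark}
The visual boundary of $F_2\times\Z^\ell$ is the join of a Cantor set with the sphere $S^{\ell-1}$. Collapsing the join of one point of the Cantor set with this sphere yields the space in Theorem \ref{explicit}. A finite dimensional cell-like image of a boundary is again a boundary \cite{Be96}. So $\SL(n,\Z)$ has a boundary in common with $F_2\times\Z^{n(n-1)/2-1}$. In particular, the topological type of a boundary does not detect property (T).\hfill$\blacksquare$
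\end{remark}

Our construction leaves the following open.

\begin{question}
Does $\SL(n,\Z)$ admit an $\mathcal{EZ}$-structure for $n\geq 3$? Does ${\rm Sp}(2g,\Z)$ admit a $\mathcal Z$-structure for $g\geq 2$?
\end{question}

\end{document}
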